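\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\maO}{\mathcal O}
\newcommand{\maH}{\mathcal H}
\newcommand{\maS}{\mathcal S}
\newcommand{\maZ}{\mathcal Z}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\ip}[1]{\langle #1\rangle}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{eg}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theo}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lem}[definition]{Lemma}
\newtheorem{cor}[definition]{Corollary}

\begin{document}

\title{Singularity ideals and the Plancherel formula for $p$-adic varieties}
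\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Plancherel formula of Harish-Chandra's type for every smooth algebraic variety with an action of a reductive $p$-adic group. In each Bernstein component the spectrum lies on finitely many compact tori, and the densities are rational functions. The proof studies the ideal of functions that make a spectral measure regular. An application shows that relative discrete series occur in toric families, as Sakellaridis and Venkatesh conjectured for spherical varieties.
\end{abstract}

\maketitle

\section{Introduction}

Harish-Chandra's Plancherel formula for a reductive $p$-adic group $G$ has a rigid shape. The spectrum consists of compact tori of induced representations, finitely many at each level, and the density on each torus is a rational function \cite{W}. When $G$ acts on an algebraic variety $X$, general theory decomposes $L^2(X)$ over the unitary dual but gives no information on the type of the measure. It could be singular, or have infinitely many atoms of a given level.

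Much is known when $X$ is spherical. Following ideas of Bernstein (see \cite{B88}), Sakellaridis and Venkatesh \cite{SV} developed a scattering theory for wavefront spherical varieties of split groups. It is conditional, in particular on their Discrete Series Conjecture \cite[Conjecture 9.4.6]{SV}, which predicts that the discrete series modulo the center of $X$ form algebraic families parametrized by tori of unramified characters. They proved this for factorizable varieties, where the families come from twisting by characters of $G$, and in some further cases by unfolding. Delorme \cite{Del} obtained the full decomposition for symmetric spaces. These works rest on the geometry at infinity of a spherical variety. We know of no earlier description of the type of the spectrum for a general $p$-adic $G$-variety.

In this paper we show that the shape of Harish-Chandra's formula persists for \emph{every} smooth $G$-variety over a finite extension of $\QQ_p$. The group need not be split, the variety need not be spherical or homogeneous, and multiplicities may be infinite. In each Bernstein component the spectral measure of $L^2(X)$ is a finite sum of rational densities on cosets of compact tori (Theorem \ref{plancherel}), and these carry rational families of induced representations (Theorem \ref{families}). Thus there is no singular continuous spectrum, and there are only finitely many discrete series of each level. As an application we prove that the discrete spectrum modulo the center is exhausted by toric families (Theorem \ref{discrete}). This gives the families and the norm decomposition predicted by the Discrete Series Conjecture. We do not identify the tori. In particular we neither relate them to the dual group of a spherical variety nor show that one torus serves for all discrete families. Twists by Whittaker characters are not treated.

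The method is phrased in terms adapted from Dave and Kunzinger \cite{DK}. They attach to a generalized function the ideal of those operators that make it regular, prove that a regular distribution is a smooth function, and recover the singularities as the zero set of the ideal. We attach a similar ideal to the spectral measures of the Bernstein center, which live on a complex torus. First we show that the ideal of such a measure contains a product of binomials. Next we show that a regular measure is a polynomial density on a compact torus. What remains of the measure is then carried by the zero set of the binomials, a union of smaller tori, and the argument can be repeated there. No compactification of $X$ is needed, since the geometry enters only through Denef's theorem on $p$-adic integrals \cite{De85}.

Several ingredients have precedents. Our difference operators are of the kind used by Dahmen and Micchelli \cite{DM} for partition functions. Constructibility in the spherical Hecke algebra was studied by Casselman, Cely and Hales \cite{CCH}. Opdam \cite{Op} found compact cosets in the spectrum of affine Hecke algebras by shifting contours. For real groups, Kitagawa \cite{Ki} proved an algebraic theorem on affine supports of the center of the enveloping algebra, and Harris and Oshima \cite{HO} studied the asymptotic support of the Plancherel measure of general homogeneous spaces.

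\section{Constructible functions}

Here we fix notation and describe the two sources of constructible functions that will be needed. A lattice is a free abelian group of finite rank. A polyhedron in a lattice is a subset defined by finitely many affine inequalities with rational coefficients. We write $\NN=\{0,1,2,\dots\}$.

\begin{definition}
A function on a lattice $\Lambda$ is \emph{constructible} if it is a linear combination of functions $1_P\,p\,\chi$, where $P$ is a polyhedron, $p$ a polynomial and $\chi\in\Hom(\Lambda,\CC^\times)$. A set of functions on $\Lambda$ is \emph{uniformly constructible} if it lies in the span of the slices $f(\cdot,\gamma)$, $\gamma\in\ZZ^N$, of finitely many constructible functions $f$ on $\Lambda\times\ZZ^N$.
\end{definition}

Constructible functions form an algebra, stable under affine substitutions. It contains the indicator of any coset of a sublattice of finite index, since this is a combination of characters. Uniform constructibility is preserved by taking finite unions, by restriction to a sublattice, and by passing to the span of all translates. The following fact is standard.

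\begin{lem}\label{sums}
If $f$ is constructible on $\Lambda\times\ZZ^k$ and $\sum_n f(\lambda,n)$ converges absolutely for every $\lambda$, then this sum is constructible on $\Lambda$.
\end{lem}

\begin{proof}
By Fubini's theorem we may take $k=1$. Each inequality in which $n$ occurs reads $n\ge b(\lambda)$ or $n<b(\lambda)$, with $b$ the integer part of a rational affine function. Include $b=0$ among these. Cut $\Lambda$ into finitely many intersections of polyhedra with cosets of finite index, on which the functions $b$ are affine and have a fixed order. Between consecutive $b$'s, and beyond the extreme ones,
\[f(\lambda,n)=\sum_{c,j}f_{c,j}(\lambda)\,n^jc^n\]
with constructible coefficients. Each $n^jc^n$ equals $g(n+1)-g(n)$, where $g$ is a polynomial times $c^n$, and $g(b(\lambda))$ is constructible on each piece. This settles the bounded ranges. On an unbounded range, convergence forces $f_{c,j}(\lambda)=0$ unless $c^n$ decays in that direction. The remaining terms are summed with the same $g$.
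\end{proof}

Let $T=\Hom(\Lambda,\CC^\times)$. We write $t^\lambda$ for $t(\lambda)$, so that $\maO(T)=\CC[\Lambda]$. A \emph{binomial} is a function $t^\lambda-c$ with $c\ne0$. A \emph{coset} means a coset of a subtorus $T'\subset T$. A \emph{compact coset} is a coset $S$ of the maximal compact subgroup $T'_c$ of a subtorus, and $ds$ denotes its invariant probability measure. The measures $ds$ of distinct compact cosets are mutually singular. The \emph{moments} of a compactly supported measure $\mu$ on $T$ are the function $\lambda\mapsto\int t^\lambda\,d\mu$.

\begin{eg}\label{rational}
Let $S$ be a compact coset and $s_0\in S$. The moment $\int_Ss^\lambda ds$ is $s_0^\lambda$ if $s^\lambda$ is constant on $S$, and zero otherwise. So it is constructible. Let $r$ be a product of binomials with no zero on $S$. A factor $t^\lambda-c$ that is not constant on $S$ satisfies $|s^\lambda|\neq|c|$ there, and its inverse expands in a geometric series. By Lemma \ref{sums} the moments of $r^{-1}ds$ are constructible. Hence the measures $p\,r^{-1}ds$, $p\in\maO(T)$, have uniformly constructible moments.
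\end{eg}

\begin{eg}\label{denef}
Let $F$ be a finite extension of $\QQ_p$, with ring of integers $\mathfrak o$, uniformizer $\varpi$ and residue field of order $q$. \emph{Definable} refers to the structure consisting of the field $F$, the ordered group $\ZZ$ and the map $\ord$, with parameters allowed. We use two results of Denef \cite{De85,De00}; see also \cite{Cl03,Cl04}.
\begin{enumerate}
\item Let $A\subset\ZZ^k\times F^a\times F^b$ and $\beta:A\to\ZZ$ be definable, and suppose that
\[I(n,y)=\int_{\{x\,:\,(n,y,x)\in A\}}q^{-\beta(n,y,x)}\,dx\]
is always finite. Then $I$ is a linear combination of functions $q^{\beta_0}\beta_1\cdots\beta_l$, with $\beta_i:\ZZ^k\times F^a\to\ZZ$ definable.
\item Every definable subset of $\ZZ^k\times F^a$ is a finite union of sets
\[\{(n,y): y\in Y,\ (n,\ord p_1(y),\dots,\ord p_N(y))\in P\},\]
where $Y$ is semialgebraic, the polynomials $p_i$ do not vanish on $Y$, and $P$ is a Presburger set.
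\end{enumerate}
A Presburger function is affine on each of finitely many intersections of polyhedra with cosets of finite index. Applying (2) to the graphs of the $\beta_i$, we see that the functions $I(\cdot,y)$, $y\in F^a$, are uniformly constructible on $\ZZ^k$.

The same holds if $\beta$ takes values in $\frac12\ZZ$, by splitting according to parity. It also holds if $dx$ is replaced by the measure of an algebraic volume form on a smooth variety, by using \'etale coordinates and their definable sections.
\end{eg}

\section{Regularity on a torus}

We now adapt the regularity and the wavefront ideal of \cite{DK} to functionals on a coset. Let $Y$ be a coset of $T'$, and let $\Lambda_Y\subset\Lambda$ consist of the characters trivial on $T'$. Choose a complement $\Lambda=\Lambda_Y\oplus\Lambda'$. Restriction identifies $\CC[\Lambda']$ with $\maO(Y)$. A linear functional $u$ on $\maO(Y)$ is thus the same as a function $\lambda\mapsto u(t^\lambda)$ on $\Lambda'$, and multiplication by a monomial acts on this function by translation.

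\begin{definition}
The functional $u$ is \emph{regular} if $u(t^\lambda)=0$ for all but finitely many $\lambda\in\Lambda'$. Its \emph{singularity ideal} is
\[\Sing(u)=\{r\in\maO(Y): ru\text{ is regular}\}.\]
\end{definition}

\begin{eg}
On $Y=\CC^\times$ the measure $p\,ds$ on the unit circle is regular for every Laurent polynomial $p$. The singularity ideal of $\delta_y$ is generated by $t-y$. That of $r^{-1}ds$ is generated by $r$, if $r\in\maO(Y)$ has no zero on the circle.
\end{eg}

\begin{prop}\label{walls}
Suppose a set of functionals on $\maO(Y)$ is uniformly constructible on $\Lambda'$. Then one product of binomials $t^\rho-c$, with $\rho\in\Lambda'\setminus\{0\}$, belongs to all their singularity ideals.
\end{prop}

\begin{proof}
For $\Lambda'=0$ the empty product works. Otherwise it is enough to treat the slices of a single function $1_P\,p\,\chi$ on $\Lambda'\times\ZZ^N$. Let $\alpha_i$ be the linear parts, in the variable $\lambda\in\Lambda'$, of the inequalities defining $P$. For each set $I$ of indices such that the $\alpha_i$, $i\in I$, do not span $\Hom(\Lambda',\QQ)$, choose $\rho_I\ne0$ annihilated by them. Put
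\[r=\prod_I\bigl(t^{\rho_I}-\chi(\rho_I,0)\bigr)^{1+\deg p},\]
and let $E\subset\Lambda'$ be the finite set of exponents of $r$.

Fix a slice $f$. The value $(rf)(\lambda)$ depends only on the restriction of $f$ to $\lambda+E$. Let $I(\lambda)$ index the inequalities whose truth value is not constant on $\lambda+E$. For $i\in I(\lambda)$ the number $\alpha_i(\lambda)$ lies in a bounded interval depending only on the slice. So the $\alpha_i$ with $i\in I(\lambda)$ span for only finitely many $\lambda$.

For any other $\lambda$, the indicator of the slice of $P$ agrees on $\lambda+E$ with a function invariant under translation by $\rho_{I(\lambda)}$. Hence $f$ agrees there with a function killed by the factor of $r$ indexed by $I(\lambda)$. Thus $(rf)(\lambda)=0$.
\end{proof}

\subsection{Hermitian measures}

Moments do not determine a measure on $T$, as Cauchy's theorem shows. Unitarity will supply the missing condition. Put $t^\dagger=\bar t^{-1}$. Let $\Gamma$ be a finite group of transformations $t\mapsto u\cdot g(t)$ of $T$, where $u\in T$ has finite order and $g$, the \emph{linear part}, is a group automorphism. We call $t$ \emph{Hermitian} if $t^\dagger\in\Gamma t$.

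The next lemma is a special case of Bishop's theorem \cite{Bi}.

\begin{lem}\label{dense}
Let $C$ be a compact Hausdorff space and let $A$ be an algebra of continuous functions separating its points. Suppose $A$ contains a unital subalgebra $B$, closed under complex conjugation, whose joint level sets are finite. Then $A$ is uniformly dense in the continuous functions.
\end{lem}

\begin{proof}
By the Stone--Weierstrass theorem the closure of $B$ contains all continuous functions on the space of level sets. Let $h$ be continuous and $\varepsilon>0$. For each level set $E$ choose $a_E\in A$ equal to $h$ on $E$. Then $|a_E-h|<\varepsilon$ on an open union of level sets containing $E$. Take a finite partition of unity $(b_E)$ on the space of level sets, subordinate to this cover. The function $\sum b_Ea_E$ lies in the closure of $A$ and is within $\varepsilon$ of $h$.
\end{proof}

For a coset $Y$ of $T'$, let $\Gamma_Y$ consist of the elements of $\Gamma$ whose linear part preserves $T'$. Fix a rational inner product on $\Lambda$ invariant under all linear parts, and let $\Lambda_1\subset\Lambda$ be the orthogonal complement of $\Lambda_Y$. Then
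\[S_Y=\{t\in Y:|t^\lambda|=1\text{ for all }\lambda\in\Lambda_1\}\]
is a single coset of $T'_c$. The following is our counterpart of the theorem in \cite{DK} that regular distributions are smooth.

\begin{theo}\label{regular}
Let $\nu$ be a complex measure carried by a compact subset $C_0$ of $\{t\in Y:t^\dagger\in\Gamma_Yt\}$. If $\nu$ is regular as a functional on $\maO(Y)$, then $\nu=p\,ds$ on $S_Y$ for some $p\in\maO(Y)$.
\end{theo}

\begin{proof}
On $\Lambda'$, the moments of the measure $ds$ on $S_Y$ vanish except at $0$. So there is $p$ such that $\nu$ and $p\,ds$ agree on $\maO(Y)$. It suffices to show that $\maO(Y)$ is dense in the continuous functions on $C=C_0\cup S_Y$.

Let $N$ be a common multiple of the orders of the translation parts $u$ in $\Gamma$. The linear parts of $\Gamma_Y$ preserve $\Lambda_1$. Let $B$ be the algebra of their invariants in $\CC[N\Lambda_1]$. Every $b\in B$ is $\Gamma_Y$-invariant, so $b(t^\dagger)=b(t)$ on $C_0$. The same equality holds on $S_Y$ by its definition. The function $t\mapsto\overline{b(t^\dagger)}$ belongs to $B$, and therefore $B$ is closed under conjugation on $C$. Its level sets in $Y$ are finite, because $\Lambda_Y\oplus N\Lambda_1$ has finite index in $\Lambda$. Now apply Lemma \ref{dense}.
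\end{proof}

\begin{theo}\label{structure}
Let $\mathcal M$ be a set of complex measures carried by one compact set $\Sigma\subset T$ of Hermitian points. Suppose their moments are uniformly constructible. Then there are distinct compact cosets $S_1,\dots,S_m$, and products of binomials $r_j$ with no zero on $S_j$, such that every $\mu\in\mathcal M$ has the form
\[\mu=\sum_{j=1}^m\frac{p_j}{r_j}\,ds\Big|_{S_j},\qquad p_j\in\maO(T).\]
\end{theo}

\begin{proof}
We use noetherian induction on a finite union of cosets $V$ that carries all of $\mathcal M$. Initially $V=T$, and the case $V=\emptyset$ is trivial. Let $Y$ be an irreducible component of $V$.

For each other component choose a binomial that vanishes on it but not identically on $Y$. For each $\gamma\in\Gamma\setminus\Gamma_Y$ choose $\lambda\in\Lambda_Y$ such that $(\gamma t)^\lambda$ is not constant on $Y$. Since $(t^\dagger)^\lambda$ is constant on $Y$, the set $\{t\in Y:t^\dagger=\gamma t\}$ lies in the zero set of a binomial that does not vanish identically on $Y$. Let $r'$ be the product of all these binomials.

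The measures $r'\mu$ are carried by $\Sigma\cap\{t\in Y:t^\dagger\in\Gamma_Yt\}$, and their moments are uniformly constructible on $\Lambda'$. Proposition \ref{walls} gives $r''$ in all their singularity ideals. Put $r=r'r''$. By Theorem \ref{regular} we have $r\mu=p\,ds$ on $S_Y$, with $p$ depending on $\mu$. Thus
\begin{equation}\label{peel}
\mu=\frac pr\,ds\Big|_{S_Y}+\mu|_{V\cap\{r=0\}} .
\end{equation}

On $Y$ the function $r$ is a unit times a product of binomials $t^\lambda-c$ with $\lambda\in\Lambda'$ primitive. Such a binomial is irreducible. If it has a zero on $S_Y$, it vanishes to first order along a real hypersurface of $S_Y$, which is Zariski dense in its zero set in $Y$. Since $p/r$ is integrable on $S_Y$, it has no pole along this zero set. Hence $p/r=p_1/r_1$, where $r_1$ is the product of the factors with no zero on $S_Y$. Note that $r_1$ does not depend on $\mu$.

By Example \ref{rational} the first terms in \eqref{peel} have uniformly constructible moments, and therefore so do the second terms. The latter are carried by $\Sigma$ and by $V\cap\{r=0\}$, which is a finite union of cosets strictly smaller than $V$. The induction hypothesis applies to them.
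\end{proof}

\section{The Bernstein center}

In this section we show that the natural generators of the Bernstein center are constructible as functions on the group. Let $F$ be as in Example \ref{denef}, and let $G$ be the group of $F$-points of a connected reductive group. We write $\maH=C_c^\infty(G)$ for the Hecke algebra and $e_J$ for the idempotent of a compact open subgroup $J$. Normalized parabolic induction is denoted by $I_P$. The torus of unramified characters of a reductive group $L$ is denoted by $\mathcal X(L)$.

We recall what is needed from \cite{BD}; see also \cite{Re}. Fix a Bernstein component $\Omega$. It is given by a Levi subgroup $M$ of a parabolic $P$ and an irreducible cuspidal representation $\sigma$ of $M$. After an unramified twist, the central character of $\sigma$ has finite order, and $\sigma$ is unitary. Let $T=\mathcal X(M)$, with character lattice $\Lambda$. Let $\Gamma$ be the finite group of maps $t\mapsto u\cdot w(t)$, where $w\in N_G(M)/M$ and $w\sigma\simeq\sigma\otimes u$. Comparing central characters shows that each such $u$ has finite order.

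The irreducible representations in $\Omega$ are the subquotients of the $I_P(\sigma\otimes t)$. The length of $I_P(\sigma\otimes t)$ is bounded independently of $t$. The orbit $\Gamma t$ is determined by the subquotient, and we call it the cuspidal support. The algebra $\maZ_\Omega=\maO(T)^\Gamma$ acts functorially on all smooth representations. An element $z$ acts by $z(t)$ on $I_P(\sigma\otimes t)$ and by zero on the other components. A subscript $\Omega$ will denote the image under its unit $1_\Omega$.

For small $J$ every irreducible representation in $\Omega$ has a nonzero $J$-fixed vector. Every representation in $\Omega$ is then generated by its $J$-fixed vectors, and taking these is an equivalence with the category of modules over $(e_J\maH e_J)_\Omega$. This algebra is a finite $\maZ_\Omega$-module. For any $J$, only finitely many components contain a representation with nonzero $J$-fixed vectors. We set
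\[z_\lambda(t)=\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}(\gamma t)^\lambda\qquad(\lambda\in\Lambda).\]

\begin{lem}\label{identity}
For $h\in\maH$ the function $\lambda\mapsto(z_\lambda h)(1)$ is constructible.
\end{lem}

\begin{proof}
By the Plancherel formula for $G$ \cite[VIII.1]{W}, for $z\in\maZ_\Omega$ the value $(zh)(1)$ is a finite linear combination, with coefficients independent of $z$, of integrals
\[\int_{\mathcal X(L)_c}z(t_0\chi|_M)\,\operatorname{tr}I_Q(\delta\otimes\chi)(h)\,m(\delta\otimes\chi)\,d\chi .\]
Here $Q$ is a parabolic with Levi subgroup $L\supset M$, and $\delta$ is a discrete series of $L$ with cuspidal support $\sigma\otimes t_0$. The trace is a regular function of $\chi$. Harish-Chandra's function $m$ is a product over roots of rational functions of a single monomial in $\chi$, each regular for unitary $\chi$ \cite[V.2]{W}. So its denominator is a product of binomials with no zero on $\mathcal X(L)_c$.

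The function $z_\lambda(t_0\chi|_M)$ is a finite sum of terms, each a character of $\lambda$ times a monomial in $\chi$ whose exponent is linear in $\lambda$. The claim follows from Example \ref{rational}.
\end{proof}

Fix a maximal split torus $A_0\subset M$ and a system of positive roots. Given dominant cocharacters $e_1,\dots,e_k$ of $A_0$, put $a_i=e_i(\varpi)$ and $a^n=a_1^{n_1}\cdots a_k^{n_k}$.

\begin{prop}\label{center}
For $h\in\maH$ the function $(\lambda,n)\mapsto(z_\lambda h)(a^n)$ on $\Lambda\times\NN^k$, extended by zero, is constructible.
\end{prop}

\begin{proof}
Choose a compact open subgroup $J'$ under which $h$ is bi-invariant and which has Iwahori factorizations for the standard parabolic subgroups. Put $U_i=e_{J'}a_i^{-1}e_{J'}$. By \cite[\S4.1]{Ca} the map $a\mapsto e_{J'}a^{-1}e_{J'}$ is multiplicative on the dominant elements of $A_0$. Hence
\begin{equation}\label{shift}
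(z_\lambda h)(a^n)=(z_\lambda h*U_1^{n_1}*\cdots*U_k^{n_k})(1).
\end{equation}

By the same reference, the nonzero eigenvalues of $U_i$ on $I_P(\sigma\otimes t)^{J'}$ are eigenvalues of $a_i^{-1}$ on the Jacquet module for the parabolic whose unipotent radical it contracts. By the geometric lemma \cite[2.12]{BZ} these belong to a finite list of functions $c\,t^\nu$. The dimension of $I_P(\sigma\otimes t)^{J'}$ does not depend on $t$. So there is a monic polynomial $Q_i\in\maZ_\Omega[x]$, whose roots in $\maO(T)$ are $0$ and functions $c\,t^\nu$, such that $Q_i(U_i)$ kills all these spaces. An element of $\maH$ that kills every irreducible representation is zero. Thus $1_\Omega Q_i(U_i)=0$.

Write $x^n\equiv\sum_{j<\deg Q_i}q_{i,n,j}\,x^j$ modulo $Q_i$, with $q_{i,n,j}\in\maZ_\Omega$. The series $\sum_nq_{i,n,j}\,y^n$ is an element of $\maO(T)[y]$ divided by a product of factors $1-c\,t^\nu y$. Expand these factors geometrically. Lemma \ref{sums} shows that the coefficient $q_{i,n,j}[\nu]$ of $t^\nu$ in $q_{i,n,j}$ is constructible in $(n,\nu)$.

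For $\Gamma$-invariant $f$ we have $z_\lambda f=\sum_\nu f[\nu]z_{\lambda+\nu}$. So \eqref{shift} is the sum, over finitely many $(j_1,\dots,j_k)$, of
\[\sum_{\nu_1,\dots,\nu_k}\ \prod_{i}q_{i,n_i,j_i}[\nu_i]\cdot\bigl(z_{\lambda+\nu_1+\dots+\nu_k}\,h*U_1^{j_1}*\cdots*U_k^{j_k}\bigr)(1).\]
For each $(\lambda,n)$ this sum is finite. Lemmas \ref{identity} and \ref{sums} finish the proof.
\end{proof}

\section{The spectrum of a $G$-variety}

We now bring in the variety. Let $X$ be the set of $F$-points of a smooth variety with an algebraic action of our reductive group. Let $\maS$ be the space of locally constant, compactly supported half-densities on $X$. Its completion is $L^2(X)$, and we denote the unitary action of $G$ by $\Pi$.

Decompose $L^2(X)$ as a direct integral of irreducible representations. For $\Phi,\Psi\in\maS$, push the measure $\ip{\Phi_\pi,\Psi_\pi}\,d\pi$, restricted to $\Omega$, forward to $T/\Gamma$ by the cuspidal support. Its $\Gamma$-invariant lift to $T$ is the \emph{spectral measure} $\mu_{\Phi,\Psi}$. It satisfies
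\[\int z\,d\mu_{\Phi,\Psi}=\ip{z\Phi,\Psi}\quad(z\in\maZ_\Omega),\qquad\int t^\lambda\,d\mu_{\Phi,\Psi}=\ip{z_\lambda\Phi,\Psi}.\]

All these measures are carried by one compact set $\Sigma$ of Hermitian points. Indeed, for small $J$ the scalar by which $z$ acts on an irreducible unitary representation in $\Omega$ is bounded by $\|ze_J\|_{L^1}$, and $T\to T/\Gamma$ is proper. Moreover, the Hermitian dual of $I_P(\sigma\otimes t)$ is $I_P(\sigma\otimes t^\dagger)$.

\begin{lem}\label{coefficients}
For fixed $J$ and $e_1,\dots,e_k$, the functions $n\mapsto\ip{\Pi(a^n)\Phi,\Psi}$ with $\Phi\in\maS^J$ and $\Psi\in\maS$ are uniformly constructible on $\ZZ^k$.
\end{lem}

\begin{proof}
Put $e(x)=\prod e_i(x_i)$ for $x\in(F^\times)^k$. Choose $N\geq1$ such that $e$ maps $(1+\varpi^N\mathfrak o)^k$ into $J$. Then $\ip{\Pi(a^n)\Phi,\Psi}$ is the average of $\ip{\Pi(e(x))\Phi,\Psi}$ over the set
\[\Delta_n=\prod_i\varpi^{n_i}(1+\varpi^N\mathfrak o).\]
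These sets form a definable family, because $\varpi^\ZZ(1+\varpi^N\mathfrak o)$ is a finite union of cosets of a group of powers.

Cover the variety by finitely many affine open sets, each with a closed embedding in an affine space and a nowhere vanishing volume form $\eta$. The space $\maS$ is spanned by the half-densities $1_B|\eta|^{1/2}$, where $B$ is the intersection of one of these open sets with a ball. Such sets $B$ form finitely many definable families, with parameters in a power of $F$. For two such half-densities the average in question is a constant multiple of
\[\int_{\Delta_n}\int_{e(x)B\cap B'}\Bigl|\frac{e(x)_*\eta}{\eta'}\Bigr|^{1/2}\,|\eta'|\;d^\times x .\]
This is a finite integral of the kind considered in Example \ref{denef}.
\end{proof}

\begin{prop}\label{moments}
The measures $\mu_{\Phi,\Psi}$, with $\Phi,\Psi\in\maS$, have uniformly constructible moments.
\end{prop}

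\begin{proof}
Let $K$ be a special maximal compact subgroup adapted to $A_0$. Let $J$ be a normal open subgroup of $K$, so small that $\maS_\Omega$ is generated by its $J$-fixed vectors. For $\Phi\in\maS^J$ and $h\in\maH$ we have $\mu_{h\Phi,\Psi}=\mu_{\Phi,e_Jh^*\Psi}$. So we may assume $\Phi,\Psi\in\maS^J$.

Let $M_0$ be the centralizer of $A_0$. The group $G$ is the disjoint union of the sets $KmK$, where $m$ runs over the dominant cone of the lattice $M_0/(M_0\cap K)$. On each open face of this cone, $\vol(KmK)$ is a constant times a character of $m$ (\cite[3.2.15]{Ma}, \cite[\S3.5]{Car}). By triangulation, the lattice points of each open face form a finite disjoint union of sets $\{m_0a^n:n\in\NN^k\}$, with $a^n$ built from linearly independent dominant cocharacters. Hence
\[\ip{z_\lambda\Phi,\Psi}=\int_G(z_\lambda e_J)(g)\,\ip{\Pi(g)\Phi,\Psi}\,dg\]
is a finite sum, over these sets and over $\kappa,\kappa'\in K/J$, of constant multiples of
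\[\sum_{n\in\NN^k}\vol(Km_0a^nK)\;(z_\lambda e_J)(\kappa m_0a^n\kappa')\;\ip{\Pi(a^n)\Pi(\kappa')\Phi,\ \Pi(\kappa m_0)^{-1}\Psi}.\]

The center commutes with left and right translations. So the middle factor is $(z_\lambda h)(a^n)$ for a fixed $h\in\maH$, and it is constructible by Proposition \ref{center}. For each $\lambda$ it has finite support in $n$. The last factor is uniformly constructible by Lemma \ref{coefficients}. Apply Lemma \ref{sums}, keeping the parameters of the slices as additional variables.
\end{proof}

\begin{theo}\label{plancherel}
For every Bernstein component $\Omega$ there are finitely many distinct compact cosets $S_j\subset\Sigma$, products of binomials $r_j$ with no zero on $S_j$, and $G$-invariant positive semidefinite Hermitian forms $B_{j,s}$ on $\maS$, $s\in S_j$, with the following properties for all $\Phi,\Psi\in\maS$:
\begin{enumerate}
\item $s\mapsto r_j(s)B_{j,s}(\Phi,\Psi)$ is the restriction of a regular function on $T$;
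\item $B_{j,s}(z\Phi,\Psi)=z(s)B_{j,s}(\Phi,\Psi)$ for $z\in\maZ_\Omega$;
\item $\mu_{\Phi,\Psi}=\sum_jB_{j,s}(\Phi,\Psi)\,ds|_{S_j}$.
\end{enumerate}
In particular,
\[\ip{\Phi,\Psi}=\sum_\Omega\sum_j\int_{S_j}B_{j,s}(\Phi,\Psi)\,ds .\]
\end{theo}

\begin{proof}
By Proposition \ref{moments}, Theorem \ref{structure} applies to the spectral measures. Define $B_{j,s}(\Phi,\Psi)$ to be the value at $s$ of the density of $\mu_{\Phi,\Psi}$ on $S_j$. The densities are continuous and the measures $ds|_{S_j}$ are mutually singular, so these values are uniquely determined. They therefore inherit sesquilinearity, positivity, invariance and property (2) from the spectral measures.

We discard those $j$ for which $B_{j,s}=0$ for all $s$. For each remaining $j$ some $B_{j,s}(\Phi,\Phi)$ is a nonzero real analytic function of $s$. It is positive almost everywhere, and so $S_j\subset\Sigma$.
\end{proof}

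\begin{cor}
In each Bernstein component, the spectral measure class of $L^2(X)$ is that of a finite sum of Haar measures on compact cosets. For each compact open $J$, only finitely many inequivalent irreducible subrepresentations of $L^2(X)$ have a nonzero $J$-fixed vector.
\end{cor}

\begin{proof}
The first statement follows from the end of the previous proof. An irreducible subrepresentation produces an atom of some $\mu_{\Phi,\Phi}$. Its cuspidal support is therefore given by one of the finitely many $S_j$ that are points.
\end{proof}

\subsection{Families of induced representations}

We next split the forms $B_{j,s}$ into irreducible pieces. A \emph{toric family} for $X$ consists of the following data:
\begin{itemize}
\item a parabolic $Q$ with Levi subgroup $L$, an irreducible smooth representation $\tau$ of $L$, and a subtorus $D\subset\mathcal X(L)$;
\item for almost every $\chi\in D_c$, a nonzero $G$-map $R_\chi:\maS\to I_Q(\tau\otimes\chi)$ and an invariant inner product on its target.
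\end{itemize}
The targets are required to be irreducible. The maps and the inner products are required to depend rationally on $\chi$ when the induced representations are realized on a fixed space of functions on $K$.

We use generic irreducibility in the form given by Dat \cite[Theorem 5.1]{Dat}. Let $\psi$ be an unramified character of $L$ with values in an extension field $\KK$ of $\CC$. Suppose $\KK$ has a discrete valuation $v$, trivial on $\CC$, such that $v\circ\psi$ is a regular element of $\mathfrak a_L^*$. Then $I_Q(\tau\otimes\psi)$ is absolutely irreducible over $\KK$ for every irreducible complex representation $\tau$ of $L$.

\begin{theo}\label{families}
There are countably many toric families $(Q_l,\tau_l,D_l,R_{l,\chi})$ such that
\[\|\Phi\|^2=\sum_l\int_{D_{l,c}}\|R_{l,\chi}\Phi\|^2\,d\chi\qquad(\Phi\in\maS).\]
Only finitely many distinct triples $(Q_l,\tau_l,D_l)$ occur in each Bernstein component. More precisely, each $S_j$ has a finite covering $\chi\mapsto s_0\chi$ by a torus $D_c$. For almost every $\chi$, the form $B_{j,s_0\chi}$ is the sum of the forms $\|R_{l,\chi}\,\cdot\,\|^2$ over a set of families with $D_l=D$.
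\end{theo}

\begin{proof}
It suffices to prove the last assertion, with finitely many triples for each $j$. Write $S_j=s_0T'_c$, and let $\mathfrak d\subset\mathfrak a_M^*$ be the real span of the cocharacters of $T'$. Identify $\mathfrak a_M^*$ with $\mathfrak a_M$ by a Weyl invariant inner product, and let $L\supset M$ be the centralizer of $\mathfrak d$. Then $\mathfrak d\subset\mathfrak a_L^*$, and a generic rational element $\xi\in\mathfrak d$ is regular in $\mathfrak a_L^*$. Let $Q$ be a parabolic with Levi subgroup $L$, and let $D\subset\mathcal X(L)$ be the subtorus corresponding to $\mathfrak d$. Restriction to $M$ is an isogeny $D\to T'$.

Put $\KK=\CC(D)$ and let $\psi:L\to\KK^\times$ be the tautological character. A multiple of $\xi$ defines a monomial valuation of $\KK$ to which Dat's theorem applies. Let $\tau$ run over the finitely many constituents of the representation of $L$ induced from $\sigma\otimes s_0$. The $I_Q(\tau\otimes\psi)$ are absolutely irreducible.

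Choose $J$ as in Proposition \ref{moments}. Let $\maZ_\Omega$ act on $\KK$ through $z\mapsto z(s_0\psi)$, and consider the finite-dimensional algebra
\[A=(e_J\maH e_J)_\Omega\otimes_{\maZ_\Omega}\KK .\]
We claim that its simple modules are the $I_Q(\tau\otimes\psi)^J$. Suppose $x\in A$ kills all of these. After clearing denominators, we can specialize $x$ at every $\chi\in D$. Each irreducible representation with cuspidal support $\Gamma(s_0\chi)$ is a subquotient of some $I_Q(\tau\otimes\chi)$, so every specialization of $x$ is nilpotent, of bounded order. Hence $x$ is nilpotent. The common annihilator is thus a nil ideal, which proves the claim.

Complex conjugation of functions on $D_c$ defines an involution of $\KK$. By Theorem \ref{plancherel}, the forms $B_{j,s_0\chi}$ define a $\KK$-valued invariant Hermitian form $B$ on the $A$-module $\maS_\Omega^J\otimes_{\maZ_\Omega}\KK$. It is nonnegative on $D_c$, so its null vectors form a submodule by the Cauchy--Schwarz inequality. Let $\mathcal N$ be the quotient.

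The module $\mathcal N$ has countable dimension, and each vector generates a finite-dimensional submodule. Since $B$ is anisotropic on $\mathcal N$, such a submodule has an orthogonal complement, which is again a submodule. Hence $\mathcal N$ is an orthogonal direct sum of countably many simple modules $I_Q(\tau_l\otimes\psi)^J$. With $R_l$ the projections,
\[B(\Phi,\Psi)=\sum_lB(R_l\Phi,R_l\Psi)\qquad(\Phi,\Psi\in\maS_\Omega^J),\]
and the sum is finite for each pair.

For $\chi\in D_c$ outside a null set, all these data can be specialized, the modules remain simple, the maps remain nonzero and the forms remain positive definite. By the equivalence of categories, $R_{l,\chi}$ extends to a $G$-map $\maS\to I_Q(\tau_l\otimes\chi)$. It factors through the unitarizable quotient of $\maS$ defined by $B_{j,s_0\chi}$. So its target is unitarizable, and the form on $J$-fixed vectors extends to an invariant inner product. Finally, $\maS_\Omega$ and $I_Q(\tau_l\otimes\psi)$ are generated by their $J$-fixed vectors. Hence rationality and the displayed identity extend to all vectors.
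\end{proof}

\section{Discrete series}

It remains to single out the families that are discrete modulo the center. Let $Z$ be the group of $F$-points of a central torus of $G$, and assume that $Z$ acts properly on $X$. For a homogeneous spherical variety one takes the identity component of its group of $G$-automorphisms, and replaces $G$ by $G\times Z$ if necessary. This is the setting of \cite[\S9.4]{SV}.

For a unitary character $\omega\in\hat Z$ put
\[\ip{\Phi,\Psi}_\omega=\int_Z\ip{\Pi(x)\Phi,\Psi}\,\overline{\omega(x)}\,dx .\]
The integrand has compact support, so this is continuous in $\omega$. It is a positive semidefinite invariant form, and the associated Hilbert space is $L^2(X,\omega)$. The irreducible subrepresentations of $L^2(X,\omega)$ are the \emph{relative discrete series}. Let $\|\Phi\|_{\omega,\disc}$ be the norm of the projection of $\Phi$ on their closed span, and put
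\[\|\Phi\|_\disc^2=\int_{\hat Z}\|\Phi\|^2_{\omega,\disc}\,d\omega .\]

Write $\omega_s$ for the character by which $Z$ acts on $I_P(\sigma\otimes s)$. We call a coset $S_j$ \emph{discrete} if $\dim S_j=\dim\hat Z$, and we use the same word for the toric families that it carries.

\begin{theo}\label{discrete}
Let $X$ and $Z$ be as above.
\begin{enumerate}
\item For each $\Omega$ there are constants $c_j>0$ such that, for every $\omega\in\hat Z$,
\[\|\Phi_\Omega\|_{\omega,\disc}^2=\sum_{S_j\text{ discrete}}c_j\sum_{s\in S_j,\ \omega_s=\omega}B_{j,s}(\Phi,\Phi).\]
\item For each $J$, the number of inequivalent relative discrete series in $L^2(X,\omega)$ with a nonzero $J$-fixed vector is bounded independently of $\omega$.
\item For each discrete family, restriction $D_l\to\mathcal X(Z)$ is an isogeny, and $I_{Q_l}(\tau_l\otimes\chi)$ is a relative discrete series for almost every $\chi\in D_{l,c}$. These families exhaust the discrete spectrum:
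\[\|\Phi\|^2_\disc=\sum_{l\text{ discrete}}\int_{D_{l,c}}\|R_{l,\chi}\Phi\|^2\,d\chi\qquad(\Phi\in\maS).\]
\end{enumerate}
\end{theo}

\begin{proof}
For $x\in Z$ and $z\in\maZ_\Omega$, Fourier inversion on $Z$ and Theorem \ref{plancherel} give
\[\int_{\hat Z}\omega(x)\ip{z\Phi,\Psi}_\omega\,d\omega=\ip{\Pi(x)z\Phi,\Psi}=\sum_j\int_{S_j}\omega_s(x)\,z(s)\,B_{j,s}(\Phi,\Psi)\,ds .\]
Thus $\ip{z\Phi,\Psi}_\omega\,d\omega$ is the push-forward of $z\mu_{\Phi,\Psi}$ under $s\mapsto\omega_s$.

On $S_j$ this map is a translate of a homomorphism into a connected component of $\hat Z$. Take $z=1_\Omega$ and $\Psi=\Phi$. By positivity, the image of $S_j$ has positive measure, so it is the whole component. Let $S_j(\omega)$ be the fibre over $\omega$, with the Haar measure $d_\omega s$ that disintegrates $ds$ over $d\omega$. Then
\begin{equation}\label{fibre}
\ip{z\Phi,\Psi}_\omega=\sum_j\int_{S_j(\omega)}z(s)\,B_{j,s}(\Phi,\Psi)\,d_\omega s
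\end{equation}
for almost every $\omega$. Both sides are continuous in $\omega$, because the densities have no poles on $S_j$. So \eqref{fibre} holds for every $\omega$.

The algebra $\maZ_\Omega$ is dense in the continuous functions on $\Sigma/\Gamma$, by the Stone--Weierstrass theorem. Therefore \eqref{fibre} gives the spectral measures of $L^2(X,\omega)$ on $T/\Gamma$. The terms with fibres of positive dimension have no atoms. The other terms come from the discrete $S_j$ and are finite sums of atoms.

An irreducible subrepresentation is an eigenspace summand for $\maZ_\Omega$. Conversely, each eigenspace is a direct sum of irreducible representations, since only finitely many of these have a given cuspidal support. Hence the atomic part is exactly the discrete part, which proves (1). Statement (2) follows, since the number of points in a finite fibre $S_j(\omega)$ is independent of $\omega$ in the relevant component.

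For (3), the map from a discrete $S_j$ to its component of $\hat Z$ is a finite covering. So $D_l\to\mathcal X(Z)$ is an isogeny. Integrate (1) over $\omega$, sum over $\Omega$ and insert Theorem \ref{families} to obtain the formula. Finally, for almost every $\chi$ and for $\omega=\omega_{s_0\chi}$,
\[\|R_{l,\chi}\Phi\|^2\le B_{j,s_0\chi}(\Phi,\Phi)\le c_j^{-1}\|\Phi\|_\omega^2 .\]
So $R_{l,\chi}$ extends to a nonzero bounded intertwining operator on $L^2(X,\omega)$. Its adjoint embeds the completion of $I_{Q_l}(\tau_l\otimes\chi)$ in $L^2(X,\omega)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BD} {\sc Bernstein, J.}, Le ``centre'' de Bernstein (r\'edig\'e par P. Deligne), in {\em Repr\'esentations des groupes r\'eductifs sur un corps local}, Hermann, Paris, 1984, 1--32.

\bibitem{B88} {\sc Bernstein, J.}, On the support of Plancherel measure, {\em J. Geom. Phys.} 5 (1988), 663--710.

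\bibitem{BZ} {\sc Bernstein, I. N., Zelevinsky, A. V.}, Induced representations of reductive $p$-adic groups I, {\em Ann. Sci. \'Ecole Norm. Sup.} 10 (1977), 441--472.

\bibitem{Bi} {\sc Bishop, E.}, A generalization of the Stone--Weierstrass theorem, {\em Pacific J. Math.} 11 (1961), 777--783.

\bibitem{Car} {\sc Cartier, P.}, Representations of $p$-adic groups: a survey, {\em Proc. Sympos. Pure Math.} 33, part 1 (1979), 111--155.

\bibitem{Ca} {\sc Casselman, W.}, {\em Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.

\bibitem{CCH} {\sc Casselman, W., Cely, J., Hales, T.}, The spherical Hecke algebra, partition functions, and motivic integration, {\em Trans. Amer. Math. Soc.} 371 (2019).

\bibitem{Cl03} {\sc Cluckers, R.}, Presburger sets and $p$-minimal fields, {\em J. Symbolic Logic} 68 (2003), 153--162.

\bibitem{Cl04} {\sc Cluckers, R.}, Analytic $p$-adic cell decomposition and integrals, {\em Trans. Amer. Math. Soc.} 356 (2004), 1489--1499.

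\bibitem{DM} {\sc Dahmen, W., Micchelli, C. A.}, The number of solutions to linear Diophantine equations and multivariate splines, {\em Trans. Amer. Math. Soc.} 308 (1988), 509--532.

\bibitem{Dat} {\sc Dat, J.-F.}, $\nu$-tempered representations of $p$-adic groups, I: $\ell$-adic case, {\em Duke Math. J.} 126 (2005), 397--469.

\bibitem{DK} {\sc Dave, S., Kunzinger, M.}, Singularity structures for noncommutative spaces, arXiv preprint, November 2011.

\bibitem{Del} {\sc Delorme, P.}, Neighborhoods at infinity and the Plancherel formula for a reductive $p$-adic symmetric space, {\em Math. Ann.} 370 (2018), 1177--1229.

\bibitem{De85} {\sc Denef, J.}, On the evaluation of certain $p$-adic integrals, in {\em S\'eminaire de th\'eorie des nombres, Paris 1983--84}, Progr. Math. 59, Birkh\"auser, 1985, 25--47.

\bibitem{De00} {\sc Denef, J.}, Arithmetic and geometric applications of quantifier elimination for valued fields, in {\em Model theory, algebra, and geometry}, MSRI Publ. 39, 2000, 173--198.

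\bibitem{HO} {\sc Harris, B., Oshima, Y.}, On the asymptotic support of Plancherel measures for homogeneous spaces, arXiv:2201.11293.

\bibitem{Ki} {\sc Kitagawa, M.}, Cartan subalgebras for restrictions of $\mathfrak g$-modules, arXiv:2405.10382.

\bibitem{Ma} {\sc Macdonald, I. G.}, {\em Spherical functions on a group of $p$-adic type}, Publ. Ramanujan Institute 2, Madras, 1971.

\bibitem{Op} {\sc Opdam, E.}, On the spectral decomposition of affine Hecke algebras, {\em J. Inst. Math. Jussieu} 3 (2004), 531--648.

\bibitem{Re} {\sc Renard, D.}, {\em Repr\'esentations des groupes r\'eductifs $p$-adiques}, Cours Sp\'ecialis\'es 17, Soc. Math. France, 2010.

\bibitem{SV} {\sc Sakellaridis, Y., Venkatesh, A.}, {\em Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).

\bibitem{W} {\sc Waldspurger, J.-L.}, La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra), {\em J. Inst. Math. Jussieu} 2 (2003), 235--333.

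\end{thebibliography}
\end{document}
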